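\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\L{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}
\def\div{{\rm div}\,}
\def\curl{{\rm curl}\,}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}

\begin{document}

\title{Uniqueness by Generic Transport Noise without Anomalous Dissipation for the 2D Euler and Boussinesq Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rough Kraichnan noise restores uniqueness for the 2D Euler equation with $L^p$ vorticity, but it acts like a viscosity: enstrophy is lost and the vorticity is no longer carried by a flow. We show that uniqueness can be restored with no such loss. For a Baire generic homogeneous Gaussian transport noise on the torus, every initial vorticity in $L^p$, $1<p<\infty$, gives rise to exactly one weak solution. This solution is transported by an invertible measure-preserving flow, conserves all Casimirs, and is the strong $L^p$ limit of viscous solutions. The Kraichnan noise itself is the sum of two explicit independent noises, each of which restores uniqueness and neither of which dissipates. For the Boussinesq system with zero viscosity and zero diffusivity, driven by two imperfectly correlated copies of a generic noise, we prove global well-posedness with conservation of the temperature distribution.
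\end{abstract}

\section{Introduction}

We study the vorticity form of the 2D Euler equation with transport noise on $[0,T]\times\T^2$,
\begin{equation}\label{Euler}
\d\omega+u\cdot\nabla\omega\,\d t+\circ\,\d W\cdot\nabla\omega=0,\qquad u=K*\omega,
\end{equation}
together with the Boussinesq system without viscosity and without diffusivity,
\begin{equation}\label{Bouss}
\left\{\begin{aligned}
&\d\omega+u\cdot\nabla\omega\,\d t+\circ\,\d W\cdot\nabla\omega=\partial_1\theta\,\d t,\\
&\d\theta+u\cdot\nabla\theta\,\d t+\circ\,\d\widetilde W\cdot\nabla\theta=0,\qquad u=K*\omega.
\end{aligned}\right.
\end{equation}
Here $\T^2=(\R/2\pi\Z)^2$, the vorticity has zero mean, $K$ is the Biot--Savart kernel and $\circ$ denotes Stratonovich integration. The noise is Brownian in time, and homogeneous and divergence free in space:
\begin{equation}\label{noise}
W(t,x)=\sum_{k\in\Z_0^2}\sigma_k(x)W^k_t,\qquad \sigma_k(x)=\sqrt{q_k}\,\big(\cos (k\cdot x)+\sin (k\cdot x)\big)\,n_k,\qquad n_k=\frac{k^\perp}{|k|},
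\end{equation}
where $\Z_0^2=\Z^2\setminus\{0\}$ and the $W^k$ are independent real Brownian motions. The \emph{spectrum} $q=(q_k)$ is even, nonnegative and summable. The Kraichnan noise of index $\alpha\in(0,1)$ has spectrum
\[
\kappa^\alpha_k=|k|^{-2-2\alpha}.
\]
In \eqref{Bouss}, $\widetilde W=\varrho W+\sqrt{1-\varrho^2}\,W'$, where $W'$ is an independent copy of $W$ and $\varrho\in[0,1]$.

\subsection{Motivations}

A smooth solution of the deterministic 2D Euler equation rearranges its initial vorticity by a measure-preserving flow. It therefore conserves the Casimirs $\int F(\omega)\,\d x$, among them the enstrophy. Bounded vorticities evolve uniquely \cite{Yud}. For $\omega_0\in L^p$, $1<p<\infty$, Lagrangian solutions still exist and arise as inviscid limits \cite{CCS}, but uniqueness fails. Vishik \cite{Vis} showed this in the presence of a force, and Bru\`e, Colombo and Kumar \cite{BCK} showed it for unforced weak solutions on $\T^2$ with $p$ close to $1$. The recent preprints \cite{Choi,Coi,HQSZ} give unforced counterexamples in the plane for every finite $p$, in which both solutions are renormalized or Lagrangian. So the conservation laws do not select a solution.

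It has long been hoped that a random perturbation could do so while respecting the structure of the equation, see \cite{Fla}. The model result is that of Flandoli, Gubinelli and Priola \cite{FGP} for linear transport with H\"older drift, where noise gives uniqueness and the solution is the initial datum carried by a flow. Their noise is constant in space, and they observe that it cannot help the Euler equation. Space dependent transport noise is the natural substitute, because it formally keeps the Lagrangian structure and all Casimirs \cite{Holm}. For smooth noise this leads to uniqueness for bounded vorticity \cite{BFM} and, for generic coefficients, to well-posedness of point vortex dynamics \cite{FGP2}. For $L^2$ vorticity, Flandoli, Galeati and Luo \cite{FGL} proved approximate uniqueness: all weak solutions are close to each other if the noise is spread over enough modes.

Exact uniqueness was obtained by Coghi and Maurelli \cite{CM} with Kraichnan noise on $\R^2$. Their result was extended to all $p>1$ by Jiao and Luo \cite{JL1}, and to the range $\alpha\le1-1/p$ by Bagnara and Galeati \cite{BG}. Luo and Tang \cite{LT} treat $L^2$ data on the torus. The starting point of the present work is the paper of Jiao and Luo \cite{JL} on the inviscid Boussinesq system. They single out the system without thermal diffusion as the natural problem, but keep the diffusion because they need to bound $\nabla\theta$.

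These uniqueness theorems rest on anomalous regularization: Kraichnan noise behaves like the dissipative operator $-(-\Delta)^{1-\alpha}$. The same effect destroys the structure for which transport noise was chosen. Galeati, Luongo and Pappalettera \cite{GLP} show that unbounded vorticity becomes bounded at once and that, for $\alpha<1/2$, enstrophy is dissipated; see also \cite{LT}. Even without drift, particle trajectories split and there is no flow of maps \cite{LJR}. To our knowledge, no noise was known to restore uniqueness in $L^p$ and also keep the vorticity a rearrangement of its initial value.

We prove that such noises exist and that they are typical in the sense of Baire. Hence uniqueness by transport noise requires neither anomalous dissipation nor any gain of regularity of the solution.

\subsection{Main results}

Put $A=\frac12\sum_kq_k(n_k\cdot\nabla)^2$. The It\^o form of \eqref{Bouss} is
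\begin{equation}\label{Ito}
\left\{\begin{aligned}
&\d\omega+\curl\div(u\otimes u)\,\d t+\sum_k\div(\sigma_k\omega)\,\d W^k=(A\omega+\partial_1\theta)\,\d t,\\
&\d\theta+\div(u\theta)\,\d t+\sum_k\div(\sigma_k\theta)\,\d\widetilde W^k=A\theta\,\d t.
\end{aligned}\right.
\end{equation}
We fix $T<\infty$ and a filtered probability space that satisfies the usual conditions and carries the Brownian motions. Initial data are deterministic. Solutions are adapted, have paths in $C_TH^{-1}$ and satisfy \eqref{Ito} against smooth test functions. An \emph{$L^p$-solution of \eqref{Euler}} is such a process with $\theta=0$ and $\sup_t\|\omega_t\|_{L^p}<\infty$ a.s. For a \emph{solution of \eqref{Bouss}} we require $\sup_t(\|\omega_t\|_{L^2}+\|\theta_t\|_{L^\infty})<\infty$ a.s. No energy inequality, moment bound or further regularity is assumed.

A \emph{Lagrangian flow} of $(u,W)$ is a process $X_t(x)\in\R^2$, $x\in[0,2\pi)^2$, progressively measurable jointly with $x$, that has two properties. First, for a.e.\ $x$ it is a continuous solution of
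\begin{equation}\label{SDE}
\d X_t=u_t(X_t)\,\d t+\sum_k\sigma_k(X_t)\,\d W^k_t,\qquad X_0=x.
\end{equation}
Second, a.s.\ every induced map $X_t:\T^2\to\T^2$ preserves Lebesgue measure. The flow is \emph{invertible} if a.s.\ all these maps are invertible modulo null sets. The It\^o and Stratonovich forms of \eqref{SDE} agree, since $\sigma_k\cdot\nabla\sigma_k=0$.

For $\beta\in[0,1)$, let $\cQ_\beta$ be the set of spectra with $\sum_k|k|^{2\beta}q_k<\infty$. It is complete for the corresponding weighted $\ell^1$ distance, and it parametrizes the noises \eqref{noise} with values in $H^\beta$. We say that $q$ \emph{shadows} a spectrum $r$ if
\begin{equation}\label{shadow}
\sum_{|k|>M}|q_k-r_k|<e^{-M^4}\quad\text{for infinitely many }M\in\N .
\end{equation}
Let $\cG_\alpha$ be the set of spectra that shadow both $0$ and $\kappa^\alpha$.

\begin{thm}\label{main}
Let $\beta\in[0,1)$. There is a dense $G_\delta$ set of spectra $q\in\cQ_\beta$ for which the following holds, for every $p\in(\frac1{1-\beta},\infty)$ and every mean zero $\omega_0\in L^p$.
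\begin{itemize}
\item[\rm(i)] Equation \eqref{Euler} has a pathwise unique $L^p$-solution $\omega$ with initial value $\omega_0$.
\item[\rm(ii)] The pair $(u,W)$ has a unique Lagrangian flow $X$, and it is invertible. Almost surely, $\omega\in C_TL^p$ and
\[
\omega_t=\omega_0\circ X_t^{-1}\quad\text{for all }t\in[0,T].
\]
In particular all Casimirs are conserved.
\item[\rm(iii)] Let $0\le\nu_n\to0$, and let $\omega^n$ be $L^p$-solutions of \eqref{Euler} with $\nu_n\Delta\omega^n\,\d t$ added on the right-hand side. Assume $\omega^n_0\to\omega_0$ in $L^p$ and the usual bound $\sup_t\|\omega^n_t\|_{L^p}\le\|\omega_0^n\|_{L^p}$. Then $\omega^n\to\omega$ in $C_TL^p$ in probability.
\end{itemize}
More precisely, {\rm(i)--(iii)} hold whenever $q\in\cG_\alpha$ and $0<\alpha<1-1/p$.
\end{thm}

For $\beta=0$ a single noise works for all $p>1$. Our second result concerns the Boussinesq system.

\begin{thm}\label{main2}
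Let $\varrho\in[0,1)$ and $q\in\cG_\alpha$ for some $\alpha\in(0,1/2)$; this holds for a dense $G_\delta$ subset of $\cQ_\beta$ if $\beta<1/2$. For every mean zero $\omega_0\in L^2$ and every $\theta_0\in L^\infty$, system \eqref{Bouss} has a pathwise unique solution, and $\E\sup_{t\le T}\|\omega_t\|_{L^2}^2<\infty$. The pair $(u,\widetilde W)$ has a unique Lagrangian flow $\widetilde X$, it is invertible, and a.s.
\[
\theta_t=\theta_0\circ\widetilde X_t^{-1}\quad\text{for all }t\in[0,T].
\]
\end{thm}

\begin{rmk}[Explicit noises]\label{example}
Let $N_0\ge2$ be an integer and $N_{j+1}=\lceil\exp(N_j^5)\rceil$. Set $q_k=\kappa^\alpha_k$ if $N_{2j}<|k|\le N_{2j+1}$ for some $j$, and $q_k=0$ otherwise. Since $\sum_{|k|>N}\kappa_k^\alpha\lesssim N^{-2\alpha}$, this spectrum shadows $\kappa^\alpha$ along $M=N_{2j}$ and shadows $0$ along $M=N_{2j+1}$. Hence $q$ and $\kappa^\alpha-q$ both lie in $\cG_\alpha$. The Kraichnan noise is thus, in law, the sum of two independent noises to which Theorem \ref{main} applies. Taking $N_0$ large makes the first one arbitrarily weak.
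\end{rmk}

\begin{rmk}
\begin{itemize}
\item[(1)] Apart from the endpoint, $\alpha<1-1/p$ is the full range in which uniqueness is known, or expected, for Kraichnan noise \cite{BG,GLP}.
\item[(2)] For $p\ge2$, part (iii) and the enstrophy balance of the viscous equation give $\nu_n\int_0^T\|\nabla\omega^n_t\|^2_{L^2}\,\d t\to0$ in probability. There is no anomalous regularization either. If $\omega_0\in L^2$ lies in no $L^s$ with $s>2$, then by (ii) and Sobolev embedding $\omega_t$ lies in no $H^\epsilon$ with $\epsilon>0$.
\item[(3)] Theorem \ref{main2} covers Rayleigh--Taylor data, where $\omega_0=0$ and $\theta_0$ is an indicator function. The temperature then remains an indicator function for all time.
\end{itemize}
\end{rmk}

\begin{rmk}
Genericity is meant topologically, and pure power laws are not in $\cG_\alpha$. The conserved quantities are the Casimirs; kinetic energy is in general not conserved by \eqref{Euler}, even for smooth noise. In Theorem \ref{main2} the correlation $\varrho$ may be arbitrarily close to $1$, but we do not prove existence for $\varrho=1$, which is the case written down in \cite{JL}.
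\end{rmk}

\subsection{Main strategy}

Uniqueness and conservation ask opposite things of the noise. The main point is that each needs its hypothesis only along a sequence of scales, and the two sequences can be interlaced.

Suppose that $q$ is within $\epsilon$ of $\kappa^\alpha$ above frequency $M$. We show that the Kraichnan coercivity estimate survives in a suitable space $\dot H^{-\gamma}$, $\gamma<2$, up to a growth rate $M^{2\gamma}$ and an error $\epsilon\|\omega\|_{L^p}^2$. Two solutions are then at mean square distance at most $C\epsilon\exp(CM^{2\gamma})$, which tends to zero under \eqref{shadow}. The error must be controlled by the $L^p$ norm alone, since our solutions gain no regularity. For this reason we take $\gamma=1+1/p$ when $p<2$, in place of the energy norm used in \cite{CM,JL,BG}. The argument turns approximate uniqueness in the spirit of \cite{FGL} into exact uniqueness. A related use of Baire's theorem gives well-posedness of the deterministic equation for generic initial data \cite{Lions,Gal26}; here the noise is generic and the datum is arbitrary.

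Suppose instead that $q$ has mass at most $\epsilon$ above frequency $M$. The noise then looks Lipschitz, with constant of order $M$, over about $\log(1/\epsilon)\gg M^2$ dyadic scales. The logarithmic estimate of Crippa and De Lellis \cite{CDL}, in its stochastic form \cite{Zhang}, yields a measure-preserving flow. Invertibility cannot be obtained by reversing time, because the drift depends on the past of the noise. We get it from an Eulerian estimate with a logarithmic average of mollifiers, a device also used in \cite{BJ}.

For \eqref{Bouss} we never estimate $\nabla\theta$. We add to the enstrophy a cross term whose It\^o drift cancels the production $\<\omega,\partial_1\theta\>$. This is akin to the It\^o--Tanaka trick in \cite{FGP} and to the auxiliary unknown of Hmidi, Keraani and Rousset \cite{HKR}.

\subsection{Structure of the paper and notation}

Section \ref{s2} contains the estimates on the noise and the approximate solutions. Section \ref{s3} proves uniqueness and convergence of the approximations. Section \ref{s4} constructs the flow, and Section \ref{s5} completes the proofs. Two lemmas on Fourier symbols are proved in the appendices.

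Lebesgue measure on $\T^2$ is normalized, $\hat f(\xi)=\int fe^{-i\xi\cdot x}\,\d x$ and $\|f\|_{\dot H^s}^2=\sum_{\xi\ne0}|\xi|^{2s}|\hat f(\xi)|^2$. We write $C_TE=C([0,T];E)$ and $J_n=e^{\Delta/n}$. The symbol $\lesssim$ hides a constant that does not depend on the parameters $M$, $L$, $n$ used below. We use freely that $\|K*\omega\|_{W^{1,p}}\lesssim\|\omega\|_{L^p}$ and $L^p\subset H^{1-2/(p\wedge2)}$ for $1<p<\infty$, and that $\curl\div(u\otimes u)=\div(u\omega)$ if $\omega\in L^2$.

The $L^p$ and $L^\infty$ norms of a solution are lower semicontinuous in time. So the first time $\tau_R$ at which finitely many such norms have sum greater than $R$, capped at $T$, is a stopping time. Almost surely $\tau_R=T$ for large $R$.

\section{Approximate solutions}\label{s2}

\subsection{Estimates on the noise}

For an even, possibly signed, $r\in\ell^1(\Z_0^2)$ and a weight $a:\Z^2\to\R$, define
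\[
\L_ra(\xi)=\sum_kr_k(\xi\cdot n_k)^2\big(a(\xi+k)-a(\xi)\big),\qquad
\cE_a(f,g)={\rm Re}\sum_\xi a(\xi)\hat f(\xi)\overline{\hat g(\xi)},
\]
and $\cE_a(f)=\cE_a(f,f)$. Since $k\cdot n_k=0$,
\begin{equation}\label{perp}
|\xi\cdot n_k|\le\min\{|\xi|,|\xi+k|\}.
\end{equation}
Evenness of $q$ gives $\sum_k\sigma_k(x)\otimes\sigma_k(y)=\sum_kq_k\,n_k\otimes n_k\,e^{ik\cdot(x-y)}$. Hence, for $f,g\in L^1$,
\begin{equation}\label{cov}
\sum_k\widehat{\div(\sigma_kf)}(\xi)\,\overline{\widehat{\div(\sigma_kg)}(\xi)}=\sum_kq_k(\xi\cdot n_k)^2\hat f(\xi-k)\overline{\hat g(\xi-k)}.
\end{equation}
Call a weight \emph{$p$-admissible} if $0\le a(\xi)\le C(1+|\xi|)^{-4/(p\wedge2)}$ for some $C$. For such a weight, \eqref{perp} and Sobolev embedding, applied to $f$ and to $e^{ik\cdot x}f$, give
\begin{equation}\label{abs}
\sum_{\xi,k}|r_k|(\xi\cdot n_k)^2\big(a(\xi)+a(\xi+k)\big)|\hat f(\xi)|^2\le C_{a,p}\|r\|_{\ell^1}\|f\|_{L^p}^2 .
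\end{equation}

The following balance for the energy spectrum is standard, cf.\ \cite{GGM,LT}.

\begin{lem}\label{balance}
Let $a$ be $p$-admissible, and let $f$ be an adapted process with paths in $C_TH^{-1}$ solving
\[
\d f+\sum_k\div(\sigma_kf)\,\d W^k=(Af+h)\,\d t.
\]
Let $\tau\le T$ be a stopping time such that $\|f_t\|_{L^p}$ and $\sum_\xi a|\hat f_t||\hat h_t|$ are bounded by a constant for $t<\tau$. Then
\[
\E\,\cE_a(f_\tau)=\cE_a(f_0)+\E\int_0^\tau\big(\cE_{\L_qa}(f_t)+2\cE_a(f_t,h_t)\big)\,\d t .
\]
\end{lem}

\begin{proof}
By the scalar It\^o formula and \eqref{cov}, the drift of $|\hat f(\xi)|^2$ is
\[
\sum_kq_k(\xi\cdot n_k)^2\big(|\hat f(\xi-k)|^2-|\hat f(\xi)|^2\big)+2\,{\rm Re}\,\hat f(\xi)\overline{\hat h(\xi)} .
\]
The stopped martingale part has bounded quadratic variation. Take expectations, multiply by $a(\xi)$ and sum over $\xi$. All series converge absolutely by \eqref{abs}, so we may shift $\xi$ by $k$ in the first term.
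\end{proof}

Let $a_\gamma(\xi)=|\xi|^{-2\gamma}$ for $\xi\ne0$ and $a_\gamma(0)=0$. The next lemma is a periodic version of the coercivity estimates in \cite{CM,GGM}, for exponents $\gamma\ge1$. It is proved in Appendix \ref{appA}.

\begin{lem}\label{kraichnan}
Let $0<\alpha<1$ and $1\le\gamma<2-\alpha$. There are $c,C>0$ such that
\[
\L_{\kappa^\alpha}a_\gamma(\xi)\le-c|\xi|^{2-2\alpha-2\gamma}+C|\xi|^{-2\gamma}\quad\text{for all }\xi\in\Z_0^2.
\]
\end{lem}

\begin{prop}\label{key}
Let $q$ shadow $\kappa^\alpha$, let $1<p<\infty$ and $2/(p\wedge2)\le\gamma<2-\alpha$. There are $c,C>0$ such that, for infinitely many $M\in\N$ and all $f\in L^p$,
\begin{equation}\label{keyeq}
\cE_{\L_qa_\gamma}(f)\le-c\|f\|^2_{\dot H^{1-\alpha-\gamma}}+CM^{2\gamma}\|f\|^2_{\dot H^{-\gamma}}+Ce^{-M^4}\|f\|_{L^p}^2 .
\end{equation}
\end{prop}

\begin{proof}
Take $M$ as in \eqref{shadow}. Write $q=\kappa^\alpha+r+r'$, with $r$ supported in $\{|k|\le M\}$ and $r'$ in $\{|k|>M\}$. Then $\|r\|_{\ell^1}\lesssim1$ and $\|r'\|_{\ell^1}<e^{-M^4}$. Lemma \ref{kraichnan} handles $\kappa^\alpha$, and \eqref{abs} handles $r'$ because $a_\gamma$ is $p$-admissible.

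It remains to show $|\L_ra_\gamma|\lesssim M^{2\gamma}a_\gamma$. If $|\xi|\ge2M$, evenness of $r$ and Taylor's formula give
\[
|\L_ra_\gamma(\xi)|\le\frac12\sum_k|r_k|\,|\xi|^2\,\big|a_\gamma(\xi+k)+a_\gamma(\xi-k)-2a_\gamma(\xi)\big|\lesssim M^2a_\gamma(\xi).
\]
If $0<|\xi|<2M$, then \eqref{perp} and $\gamma\ge1$ give $|\L_ra_\gamma(\xi)|\le2\|r\|_{\ell^1}\lesssim M^{2\gamma}a_\gamma(\xi)$.
\end{proof}

\subsection{Construction of approximate solutions}

Let $\omega_0\in L^2$ and $\theta_0\in L^\infty$. Denote by $W^{\le n}$ and $\widetilde W^{\le n}$ the noises restricted to the modes $|k|\le n$. We mollify and delay the velocity:
\begin{equation}\label{approx}
\left\{\begin{aligned}
&\d\omega^n+v^n\cdot\nabla\omega^n\,\d t+\circ\,\d W^{\le n}\cdot\nabla\omega^n=\partial_1\theta^n\,\d t,\\
&\d\theta^n+v^n\cdot\nabla\theta^n\,\d t+\circ\,\d\widetilde W^{\le n}\cdot\nabla\theta^n=0,\\
&v^n_t=J_nK*\omega^n_{(t-1/n)^+},\qquad(\omega^n_0,\theta^n_0)=(J_n\omega_0,J_n\theta_0).
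\end{aligned}\right.
\end{equation}
On each interval $[j/n,(j+1)/n]$ the field $v^n$ is already known, and it is adapted, smooth and divergence free. The method of stochastic characteristics \cite{Kun} gives first $\theta^n$ and then $\omega^n$ as smooth adapted solutions. The characteristics preserve measure, so
\begin{equation}\label{max}
\|\theta^n_t\|_{L^\infty}\le\|\theta_0\|_{L^\infty},\qquad\text{and}\qquad\|\omega^n_t\|_{L^\infty}\le\|\omega_0\|_{L^\infty}\ \text{ if }\theta_0=0 .
\end{equation}

\subsection{Uniform enstrophy estimate}

This subsection is needed only for Theorem \ref{main2}. We assume that $\varrho<1$ and that $q$ is not supported on a line through the origin. The latter is automatic if $q$ shadows $\kappa^\alpha$. The next lemma is proved in Appendix \ref{appB}.

\begin{lem}\label{corrector}
There are $s>2$ and $C$ with the following property. For every large $n$ there is an odd function $m:\Z^2\to\R$ such that
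\begin{equation}\label{cell}
\sum_{|k|\le n}q_k(\xi\cdot n_k)^2\big(\varrho\,m(\xi+k)-m(\xi)\big)=-\xi_1,
\end{equation}
and the Fourier multiplier $\cM$ with symbol $im$ satisfies $\|\nabla\cM\|_{L^2\to L^2}+\|\nabla\cM\|_{L^s\to L^s}\le C$.
\end{lem}

\begin{prop}\label{enstrophy}
The quantity $\E\sup_{t\le T}\|\omega^n_t\|_{L^2}^2$ is bounded uniformly for large $n$.
\end{prop}

\begin{proof}
We drop the index $n$ and put $\Theta=\|\theta_0\|_{L^\infty}$. Since all transporting fields are divergence free, $\frac12\d\|\omega\|^2_{L^2}=\<\omega,\partial_1\theta\>\,\d t$. Apply It\^o's formula to $\<\omega,\cM\theta\>$. By \eqref{cov}, the two It\^o corrections and the cross variation add up to
\[
\sum_\xi i\,\overline{\hat\omega(\xi)}\,\hat\theta(\xi)\sum_{|k|\le n}q_k(\xi\cdot n_k)^2\big(\varrho\,m(\xi+k)-m(\xi)\big)=-\<\omega,\partial_1\theta\>.
\]
Therefore $H=\frac12\|\omega\|_{L^2}^2+\<\omega,\cM\theta\>$ satisfies
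\begin{align*}
\d H={}&\big(\<\partial_1\theta,\cM\theta\>+\<\omega,v\cdot\nabla\cM\theta\>-\<\omega,\cM\div(v\theta)\>\big)\,\d t\\
&+\sum_{|k|\le n}\big(\<\omega,\sigma_k\cdot\nabla\cM\theta\>\,\d W^k-\<\omega,\cM\div(\sigma_k\theta)\>\,\d\widetilde W^k\big).
\end{align*}
Let $S_t=\sup_{t'\le t}\|\omega_{t'}\|_{L^2}$. Then $\|v_t\|_{L^{2s/(s-2)}}\lesssim\|v_t\|_{H^1}\lesssim S_t$. By Lemma \ref{corrector}, \eqref{max} and H\"older's inequality, the drift is at most $C(\Theta^2+\Theta S_t^2)$. The quadratic variation has density at most $C\|q\|_{\ell^1}\Theta^2S_t^2$. Also $|H-\frac12\|\omega\|_{L^2}^2|\le\frac14\|\omega\|^2_{L^2}+C\Theta^2$. Stop when $S_t$ exceeds $R$ and apply the Burkholder--Davis--Gundy and Gr\"onwall inequalities. The resulting bound does not depend on $n$ or $R$, and we let $R\to\infty$.
\end{proof}

\section{Uniqueness and convergence in $C_TH^{-1}$}\label{s3}

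In this section we assume only that $q$ shadows $\kappa^\alpha$.

\begin{prop}\label{unique}
If $\alpha<1-1/p$, then $L^p$-solutions of \eqref{Euler} are pathwise unique. If $\alpha<1/2$, then solutions of \eqref{Bouss} are pathwise unique.
\end{prop}

\begin{proof}
\textbf{Step 1: the Euler nonlinearity.} Let $\omega^1,\omega^2$ be $L^p$-solutions with the same initial value. Put
\[
\zeta=\omega^1-\omega^2,\qquad w=u^1-u^2,\qquad F=w\otimes u^1+u^2\otimes w .
\]
Then $\zeta$ solves the equation in Lemma \ref{balance} with $h=-\curl\div F$, and $|\hat\zeta(\xi)|=|\xi||\hat w(\xi)|$. We work before the time $\tau_R$ at which $\|\omega^1\|_{L^p}+\|\omega^2\|_{L^p}$ exceeds $R$. Choose
\[
\gamma=1\ \text{ if }p\ge2,\qquad\gamma=1+1/p\ \text{ if }p<2.
\]
In both cases $2/(p\wedge2)\le\gamma<2-\alpha$. We claim that $\sum_\xi a_\gamma|\hat\zeta||\hat h|$ is bounded and that
\begin{equation}\label{nonlin}
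|\cE_{a_\gamma}(\zeta,h)|\lesssim R\,\|\zeta\|^2_{\dot H^{1/p-\gamma}} .
\end{equation}

If $p\ge2$, then $\sum_\xi a_1|\hat\zeta||\hat h|\le\|\zeta\|_{L^2}\|F\|_{L^2}\lesssim R^3$. Since $\<w,u^2\cdot\nabla w\>=0$ and $H^{1/p}\subset L^{2p/(p-1)}$, we get, as in \cite{BG},
\[
|\cE_{a_1}(\zeta,h)|=|\<w,w\cdot\nabla u^1\>|\le\|\nabla u^1\|_{L^p}\|w\|^2_{L^{2p/(p-1)}}\lesssim R\,\|\zeta\|^2_{\dot H^{1/p-1}} .
\]
If $p<2$, then $W^{1,p}\subset L^{2p/(2-p)}$ gives $\|F\|_{L^p}\lesssim R\|w\|_{L^2}$. Hence
\[
\sum_\xi a_\gamma|\hat\zeta||\hat h|\le\sum_{\xi\neq0}|\xi|^{1-2/p}|\hat w||\hat F|\lesssim\|w\|_{L^2}\|F\|_{L^p}\lesssim R\,\|\zeta\|_{\dot H^{-1}}^2 .
\]
Here $-1=1/p-\gamma$, so the claim follows.

\textbf{Step 2: conclusion for \eqref{Euler}.} Since $1/p<1-\alpha$, Young's inequality bounds twice the left side of \eqref{nonlin} by $c\|\zeta\|^2_{\dot H^{1-\alpha-\gamma}}+C_R\|\zeta\|_{\dot H^{-\gamma}}^2$, with $c$ as in \eqref{keyeq}. Let $y(t)=\E\|\zeta_{t\wedge\tau_R}\|^2_{\dot H^{-\gamma}}$. By Lemma \ref{balance} and Proposition \ref{key}, for infinitely many $M$,
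\[
y(t)\le C_R\int_0^t\big(M^{2\gamma}y(t')+e^{-M^4}\big)\,\d t',
\]
where $C_R$ does not depend on $M$. Gr\"onwall's inequality gives
\[
y(t)\le C_RT\exp\big(C_RTM^{2\gamma}-M^4\big).
\]
As $2\gamma<4$, letting $M\to\infty$ yields $y=0$. We then let $R\to\infty$.

\textbf{Step 3: the Boussinesq system.} Now $p=2$ and $\gamma=1$, and $\tau_R$ also controls $\|\theta^1\|_{L^\infty}+\|\theta^2\|_{L^\infty}$. The difference $\eta=\theta^1-\theta^2$ has zero mean. It solves the equation in Lemma \ref{balance} with noise $\widetilde W$ and $\tilde h=-\div(u^1\eta+w\theta^2)$, which is bounded in $H^{-1}$. Let $\phi=(-\Delta)^{-1}\eta\in H^2$. Integrating by parts and using $\div u^1=0$,
\[
\cE_{a_1}(\eta,\tilde h)=\int\nabla u^1:\nabla\phi\otimes\nabla\phi\,\d x+\<\theta^2w,\nabla\phi\>
\lesssim R\,\|\eta\|_{\dot H^{-1/2}}^2+R\,\|\zeta\|_{\dot H^{-1}}\|\eta\|_{\dot H^{-1}} .
\]
The buoyancy term satisfies $\sum_\xi a_1|\hat\zeta||\widehat{\partial_1\eta}|\le\|\zeta\|_{\dot H^{-1/2}}\|\eta\|_{\dot H^{-1/2}}$. Since $\alpha<1/2$, Step 2 applies to $\|\zeta\|_{\dot H^{-1}}^2+\|\eta\|^2_{\dot H^{-1}}$.
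\end{proof}

\begin{cor}\label{conv}
In each of the following cases the sequence converges in probability in $C_TH^{-1}$. The limit is an $L^p$-solution of \eqref{Euler} in {\rm(a)} and {\rm(b)}, and a solution of \eqref{Bouss} in {\rm(c)}.
\begin{itemize}
\item[\rm(a)] $\alpha<1-1/p$, $\omega_0\in L^\infty$, $\theta_0=0$, and $\omega^n$ solves \eqref{approx}.
\item[\rm(b)] $\alpha<1-1/p$, and $\omega^n$ is as in Theorem \ref{main}{\rm(iii)}.
\item[\rm(c)] $\alpha<1/2$, $\varrho<1$, and $(\omega^n,\theta^n)$ solves \eqref{approx}.
\end{itemize}
\end{cor}

\begin{proof}
Let $Y^n=(\omega^n,\theta^n)$, with $\theta^n=0$ in (a) and (b), and with $p=2$ in (c). The variables $\sup_t(\|\omega_t^n\|_{L^p}+\|\theta^n_t\|_{L^\infty})$ are bounded in probability, by \eqref{max}, by assumption, or by Proposition \ref{enstrophy}. Before these norms exceed $R$, each Fourier coefficient of $Y^n$ is an It\^o process with coefficients bounded uniformly in $n$. So each Fourier coefficient is tight in $C([0,T])$. Since $L^p$ embeds compactly in $H^{-1}$, the sequence $Y^n$ is tight in $C_TH^{-1}$.

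Consider a limit in law of $(Y^{n_j},Y^{n_j'},(W^k)_k,(W'^k)_k)$ along two subsequences. Independence of the future increments of the noise from the past passes to the limit. The limiting noises are therefore Brownian for the filtration generated by all the limit processes.

The drift terms converge. Indeed, the velocities converge in $C_TL^2$, and so do the fields $v^n$ in (a) and (c), where $\omega^n$ and $\theta^n$ converge weakly in $L^2$. Each stochastic integral converges by \cite{KP}. For a fixed test function, the modes $|k|>N$ contribute a quadratic variation at most $CR^2\sum_{|k|>N}q_k$ before stopping, uniformly in $n$. Finally, the bounds on the norms pass to the limit by lower semicontinuity.

We obtain two solutions with the same noise and the same datum. They coincide by Proposition \ref{unique}. The Gy\"ongy--Krylov criterion \cite[Lemma 1.1]{GK} gives convergence in probability on the original space, and the same passage to the limit shows that the limit is a solution.
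\end{proof}

\section{The Lagrangian flow}\label{s4}

In this section we assume only that $q$ shadows $0$, and $M$ runs through the integers with $\sum_{|k|>M}q_k<e^{-M^4}$. Fix $1<p<\infty$. By a \emph{drift} we mean an adapted divergence free field $u$ with paths in $C_TL^2$ and $\sup_t\|u_t\|_{W^{1,p}}<\infty$ a.s.

\begin{lem}\label{flow}
Every drift $u$ has a unique Lagrangian flow $X$. Moreover, let $u^n$ be drifts converging to $u$ in $C_TL^2$ in probability, with $\sup_t\|u^n_t\|_{W^{1,p}}$ bounded in probability. Let $X^n$ be Lagrangian flows of $(u^n,W^{\le N_n})$, where $N_n\in\N\cup\{\infty\}$ and $N_n\to\infty$. Then $\sup_t|X^n_t-X_t|\to0$ in measure on $\Omega\times\T^2$.
\end{lem}

\begin{proof}
\textbf{Step 1: $(X^n)$ is Cauchy in measure.} Fix $M$ and $R$. Take $n,l$ with $N_n,N_l\ge M$, and put
\[
Z=X^n-X^l,\qquad\delta^2=e^{-M^4},\qquad\psi(z)=\log(1+|z|^2/\delta^2).
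\]
Let $\tau$ be the first time $\|u^n\|_{W^{1,p}}+\|u^l\|_{W^{1,p}}$ exceeds $R$, capped at $T$. We have $|\nabla\psi|^2+|\nabla^2\psi|\lesssim(\delta^2+|z|^2)^{-1}$. Use the Lipschitz bound on $\sigma_k$ for $|k|\le M$ and the uniform bound for $|k|>M$. The quadratic variation of $Z$ then has density at most $2\|q\|_{\ell^1}M^2|Z|^2+8\delta^2$. Thus in It\^o's formula for $\psi(Z)$, both the second order term and the density of the quadratic variation are at most $CM^2$.

Let $g$ be the maximal function of $|\nabla u^n|$. Then $\|g\|_{L^p}\lesssim R$ before $\tau$, and $|u^n(x)-u^n(y)|\lesssim|x-y|(g(x)+g(y))$ for $x,y$ outside a null set, see \cite{CDL}. The first order term is therefore bounded by a constant times
\[
g(X^n)+g(X^l)+\delta^{-1}|u^n-u^l|(X^l).
\]
Integrate in $x$, use that the flows preserve measure, and apply the Burkholder--Davis--Gundy inequality:
\[
\E\int\sup_{t\le\tau}\psi(Z_t)\,\d x\le C(M^2+R)+\frac C\delta\,\E\int_0^\tau\|u^n_t-u^l_t\|_{L^1}\,\d t .
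\]
The last term vanishes as $n,l\to\infty$. By Chebyshev's inequality, for every $\epsilon>0$,
\[
\limsup_{n,l\to\infty}\,(\P\otimes\d x)\Big(\sup_{t\le T}|Z_t|>\epsilon\Big)\le\frac{C(M^2+R)}{\log(1+\epsilon^2e^{M^4})}+\sup_{n,l}\P(\tau<T).
\]
Let $M\to\infty$ and then $R\to\infty$.

\textbf{Step 2: the limit.} Let $X$ be the limit of $X^n$. Along a subsequence, a.s., the convergence is uniform in $t$ for a.e.\ $x$. So a.s.\ every $X_t$ preserves measure. Approximating $u$ by continuous fields and using measure preservation, we find $\int_0^T\|u^n_t\circ X^n_t-u_t\circ X_t\|_{L^1}\,\d t\to0$ in probability. The stochastic integrals converge by It\^o's isometry and dominated convergence. Hence $X$ is a Lagrangian flow of $(u,W)$.

For existence, apply this to the smooth flows \cite{Kun} of $(J_nu,W^{\le n})$. For uniqueness, apply Step 1 to a sequence alternating between two flows of $(u,W)$.
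\end{proof}

A limit of invertible measure-preserving maps need not be invertible. To rule out this loss we study the linear equation
\begin{equation}\label{linear}
\d f+\div(uf)\,\d t+\sum_k\div(\sigma_kf)\,\d W^k=Af\,\d t .
\end{equation}
A \emph{bounded solution} is an adapted solution with paths in $C_TH^{-1}$ and $\sup_t\|f_t\|_{L^\infty}<\infty$ a.s.

\begin{lem}\label{noflux}
Let $u$ be a drift and $f$ a bounded solution of \eqref{linear}. Let $\tau\le T$ be a stopping time before which $\|u\|_{W^{1,p}}+\|f\|_{L^\infty}\le R$. Then $\E\|f_\tau\|_{L^2}^2=\|f_0\|_{L^2}^2$. In particular, bounded solutions are unique.
\end{lem}

\begin{proof}
Let $L=e^{M^3}$. We apply Lemma \ref{balance} with $h=-\div(uf)$ and the rapidly decreasing weight
\[
b_L(\xi)=\frac1{\log L}\int_L^{L^2}e^{-|\xi|^2/\ell^2}\,\frac{\d\ell}\ell .
\]
We have $0\le b_L\le1$, and $b_L\to1$ pointwise as $M\to\infty$. So it suffices to show that both terms under the time integral tend to zero boundedly.

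\textbf{The noise term.} For all $z\in\R^2$ we have $|z|^2b_L(z)\le L^4$ and
\[
|\nabla^2b_L(z)|\lesssim\frac1{\log L}\int_L^\infty e^{-|z|^2/(2\ell^2)}\,\frac{\d\ell}{\ell^3}\lesssim\frac1{(L^2+|z|^2)\log L}.
\]
For $|k|\le M$ we pair $k$ with $-k$ and use Taylor's formula. Here $L^2+|z|^2\gtrsim|\xi|^2$ whenever $|z-\xi|\le M$. For $|k|>M$ we use \eqref{perp}. This gives
\[
\sup_\xi|\L_qb_L(\xi)|\lesssim\frac{M^2}{\log L}+L^4e^{-M^4}=\frac1M+e^{4M^3-M^4}\longrightarrow0 .
\]

\textbf{The drift term.} Write $f^\ell=J_{2\ell^2}f$. Since $\<u\cdot\nabla f^\ell,f^\ell\>=0$,
\[
\cE_{b_L}(f,h)=\frac1{\log L}\int_L^{L^2}\big\<u\cdot\nabla f^\ell-(\div(uf))^\ell,\,f^\ell\big\>\,\frac{\d\ell}\ell .
\]
By the DiPerna--Lions lemma \cite[Lemma II.1]{DL}, the commutator is bounded in $L^1$ by $C\|\nabla u\|_{L^p}\|f\|_{L^\infty}$ and tends to zero in $L^1$ as $\ell\to\infty$. Since $\|f^\ell\|_{L^\infty}\le R$, this term also tends to zero boundedly.

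Uniqueness follows by applying the identity to the difference of two solutions.
\end{proof}

\begin{prop}\label{invert}
The Lagrangian flow $X$ of a drift $u$ is invertible. For $f_0\in L^\infty$, the unique bounded solution of \eqref{linear} is $f_0\circ X_t^{-1}$. For $f_0\in L^p$, the path $t\mapsto f_0\circ X_t^{-1}$ is a.s.\ continuous in $L^p$.
\end{prop}

\begin{proof}
The operator $U_t\varphi=\varphi\circ X_t$ is an isometry of every $L^s$. For $f_0\in L^\infty$ put $f_t=U_t^*f_0$, that is,
\begin{equation}\label{push}
\<f_t,\varphi\>=\int f_0(x)\,\varphi(X_t(x))\,\d x .
\end{equation}
Then $\|f_t\|_{L^s}\le\|f_0\|_{L^s}$ for $s=2,\infty$. It\^o's formula for $\varphi(X_t)$ and the stochastic Fubini theorem show that $f$ is a bounded solution of \eqref{linear}.

Let $\tau\le T$ be any stopping time. Apply Lemma \ref{noflux} to $\tau\wedge\tau_R$ and let $R\to\infty$. We get $\E\|f_\tau\|^2_{L^2}=\|f_0\|_{L^2}^2$, and hence $\|f_\tau\|_{L^2}=\|f_0\|_{L^2}$ a.s. The process $\|f_t\|_{L^2}^2=\sum_\xi|\hat f_t(\xi)|^2$ is optional. By the optional section theorem, a.s.\ $\|U_t^*f_0\|_{L^2}=\|f_0\|_{L^2}$ for all $t$.

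Since $U_tU_t^*$ is the orthogonal projection onto the range of $U_t$, the function $f_0$ lies in this range. Take $f_0=\cos x_j$ and $f_0=\sin x_j$ for $j=1,2$. We obtain, a.s.\ for every $t$, a Borel map $V_t:\T^2\to\T^2$ with $V_t\circ X_t={\rm id}$ a.e. Then $X_t\circ V_t\circ X_t=X_t$ a.e., and measure preservation gives $X_t\circ V_t={\rm id}$ a.e. Thus $X_t$ is invertible and $f_t=f_0\circ X_t^{-1}$.

For $f_0\in L^p$, the path $f_0\circ X_t^{-1}$ has constant norm and is weakly continuous by \eqref{push}. It is strongly continuous because $L^p$ is uniformly convex.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{main2}}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Part 1: genericity.} For $r\in\cQ_\beta$ and $j\in\N$, consider
\[
O_j(r)=\bigcup_{M\ge j}\Big\{q\in\cQ_\beta:\sum_{|k|>M}|q_k-r_k|<e^{-M^4}\Big\}.
\]
This set is open. It is dense, because replacing $q_k$ by $r_k$ for $|k|>M$ changes $q$ arbitrarily little when $M$ is large. By Baire's theorem, the spectra that shadow $r$ form a dense $G_\delta$ set, namely $\bigcap_jO_j(r)$. Now $\kappa^\alpha\in\cQ_\beta$ for $\alpha>\beta$. So the spectra in $\cQ_\beta$ that belong to $\cG_\alpha$ for all rational $\alpha\in(\beta,1)$ also form a dense $G_\delta$ set. If $p>1/(1-\beta)$, there is a rational $\alpha\in(\beta,1-1/p)$. It therefore suffices to prove (i)--(iii) for $q\in\cG_\alpha$ and $\alpha<1-1/p$.

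\textbf{Part 2: statements (i) and (ii).} Uniqueness is Proposition \ref{unique}. If $\omega_0\in L^\infty$, Corollary \ref{conv}(a) and \eqref{max} give a solution with $\|\omega_t\|_{L^\infty}\le\|\omega_0\|_{L^\infty}$. It is a bounded solution of \eqref{linear} with drift $u=K*\omega$. So (ii) follows from Lemma \ref{flow} and Proposition \ref{invert}.

For $\omega_0\in L^p$, let $\omega^n$ be the solutions just constructed from the data $J_n\omega_0$, and let $X^n$ be their flows. They conserve the $L^p$ norm. By Corollary \ref{conv}(b) with $\nu_n=0$, they converge to an $L^p$-solution $\omega$, which proves (i). The velocities converge in $C_TL^2$ in probability and are bounded in $W^{1,p}$. By Lemma \ref{flow}, $X^n$ converges to the flow $X$ of $(u,W)$. Along an a.s.\ convergent subsequence we may pass to the limit, for all $t$ and all smooth $\varphi$, in
\[
\<\omega^n_t,\varphi\>=\int J_n\omega_0(x)\,\varphi(X^n_t(x))\,\d x .
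\]
Proposition \ref{invert} now gives $\omega_t=\omega_0\circ X_t^{-1}$ and $\omega\in C_TL^p$.

\textbf{Part 3: statement (iii).} By Corollary \ref{conv}(b), every subsequence has a further subsequence along which $\omega^n\to\omega$ in $C_TH^{-1}$ a.s. Fix such a sample and let $t_n\to t$. Then $\omega^n_{t_n}\rightharpoonup\omega_t$ in $L^p$, and by (ii)
\[
\limsup_n\|\omega^n_{t_n}\|_{L^p}\le\|\omega_0\|_{L^p}=\|\omega_t\|_{L^p}.
\]
By uniform convexity, $\omega^n_{t_n}\to\omega_t$ strongly. Since $\omega\in C_TL^p$ and $(t_n)$ was arbitrary, the convergence is uniform in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Genericity was shown in Part 1 above. Existence and uniqueness follow from Corollary \ref{conv}(c) and Proposition \ref{unique}. The moment bound follows from Proposition \ref{enstrophy} and Fatou's lemma. The velocity is a drift with $p=2$, and $\theta$ is a bounded solution of \eqref{linear} with $\widetilde W$ in place of $W$. Lemma \ref{flow} and Proposition \ref{invert} give the remaining claims.
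\end{proof}

\appendix

\section{Proof of Lemma \ref{kraichnan}}\label{appA}

Let $N=|\xi|$ and $e=\xi/N$. Pairing $k$ with $-k$, and noting that $k=\pm\xi$ contribute nothing, we have
\[
\L_{\kappa^\alpha}a_\gamma(\xi)=N^{2-2\alpha-2\gamma}\,I_\xi,\qquad I_\xi=\frac1{N^2}\sum_{k\ne0,\pm\xi}g_e(k/N),
\]
where
\[
g_e(z)=\frac{(e\cdot z^\perp)^2}{2|z|^{4+2\alpha}}\big(|e+z|^{-2\gamma}+|e-z|^{-2\gamma}-2\big).
\]
It suffices to show that $I_\xi$ has a negative limit as $|\xi|\to\infty$, since finitely many $\xi$ can be absorbed in $C$.

\textbf{Step 1: convergence.} By Taylor's formula at $0$ and the inequality $|e\cdot z^\perp|\le|z\pm e|$,
\[
|g_e(z)|\lesssim|z|^{-2\alpha}+|z-e|^{2-2\gamma}+|z+e|^{2-2\gamma}\quad\text{for }|z|\le2,
\]
while $|g_e(z)|\lesssim|z|^{-2-2\alpha}$ for $|z|\ge2$. The singular points $0,\pm e$ lie on the lattice $N^{-1}\Z^2$. Hence the points within distance $\epsilon$ of them, together with those in $\{|z|>1/\epsilon\}$, contribute $O(\epsilon^{2-2\alpha}+\epsilon^{4-2\gamma}+\epsilon^{2\alpha})$ to $I_\xi$, uniformly in $\xi$. On the remaining region the functions $g_e$ are rotations of one uniformly continuous function. The Riemann sums $I_\xi$ therefore converge to $I=\int_{\R^2}g_e\,\d z$, which does not depend on $e$.

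\textbf{Step 2: the sign.} With $y=e+z$,
\[
I=\lim_{\epsilon\to0}\int_{|y-e|>\epsilon}\frac{(e\cdot y^\perp)^2}{|y-e|^{4+2\alpha}}\big(|y|^{-2\gamma}-1\big)\,\d y .
\]
On the unit disc we apply the inversion $y\mapsto y/|y|^2$, as in Zakharov's transformation in wave turbulence. It divides $|y-e|$ by $|y|$, divides $e\cdot y^\perp$ by $|y|^2$, and has Jacobian $|y|^{-4}$. It alters the excluded neighbourhood of $e$ by a set of area $O(\epsilon^3)$, on which the integrand is $O(\epsilon^{-1-2\alpha})$. This error vanishes in the limit because $\alpha<1$. Adding the integral over $\{|y|>1\}$, we find
\[
I=-\int_{|y|>1}\frac{(e\cdot y^\perp)^2}{|y-e|^{4+2\alpha}}\big(1-|y|^{-2\gamma}\big)\big(1-|y|^{2\gamma+2\alpha-4}\big)\,\d y .
\]
This is negative because $0<\gamma<2-\alpha$. \qed

\section{Proof of Lemma \ref{corrector}}\label{appB}

All sums run over $|k|\le n$. Since $q$ is not supported on a line, the quadratic form $\lambda(\xi)=\sum_kq_k(\xi\cdot n_k)^2$ is comparable to $|\xi|^2$, uniformly for large $n$. By \eqref{perp}, the formula
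\[
Pm(\xi)=\frac1{\lambda(\xi)}\sum_kq_k(\xi\cdot n_k)^2\,m(\xi+k)
\]
defines a Markov operator on $\Z_0^2$. It preserves oddness. Equation \eqref{cell} reads $m=\xi_1/\lambda+\varrho Pm$, so we set
\[
m=\sum_{j\ge0}m_j,\qquad m_j=\varrho^jP^j(\xi_1/\lambda),\qquad m_j(0)=0 .
\]
Let $\|\cdot\|_s$ denote the norm of a symbol as a Fourier multiplier on $L^s$, and put $\mu_j(\xi)=\xi\,m_j(\xi)$. We must bound $\sum_j(\|\mu_j\|_2+\|\mu_j\|_s)$ for some $s>2$, uniformly in $n$.

\textbf{Step 1: decay on $L^2$.} By \eqref{perp}, $(\xi\cdot n_k)^2\le|\xi||\xi+k|$. Also $|\xi|-|\xi+k|\le\min\{|k|,|\xi|\}$. Hence
\[
|\xi|\,P(|\cdot|^{-1})(\xi)-1=\frac1{\lambda(\xi)}\sum_{k\ne-\xi}q_k(\xi\cdot n_k)^2\,\frac{|\xi|-|\xi+k|}{|\xi+k|}\lesssim\sum_kq_k\min\Big\{\frac{|k|}{|\xi|},1\Big\}.
\]
The right side tends to zero as $|\xi|\to\infty$, uniformly in $n$. Choose $\epsilon>0$ and $\varrho_1\in(0,1)$ with $\varrho(1+\epsilon)\le\varrho_1$. Then choose $\Lambda$ so that the left side is at most $\epsilon$ for $|\xi|\ge\Lambda$. The function $b=\min\{\Lambda^{-1},|\xi|^{-1}\}$ satisfies $Pb\le(1+\epsilon)b$. For $|\xi|\ge\Lambda$ this follows from the choice of $\Lambda$, and for $|\xi|<\Lambda$ from $Pb\le\Lambda^{-1}$. Since $|m_0|\lesssim b$, we obtain $\|\mu_j\|_2=\sup_\xi|\mu_j(\xi)|\le C\varrho_1^j$.

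\textbf{Step 2: growth on $L^4$.} Since $\xi\cdot n_k=(\xi+k)\cdot n_k$,
\[
\mu_{j+1}(\xi)=\varrho\,\frac{\xi\otimes\xi}{\lambda(\xi)}\sum_kq_k\,(n_k\otimes n_k)\,\mu_j(\xi+k).
\]
By Mikhlin's theorem, $\xi\otimes\xi/\lambda(\xi)$ is a multiplier on $L^4$, uniformly for large $n$, and $\mu_0$ is its first column. Translating a symbol does not change its multiplier norm. Therefore $\|\mu_j\|_4\le C^{j+1}$.

By the Riesz--Thorin theorem, $\|\mu_j\|_s$ decays geometrically in $j$ if $s>2$ is close enough to $2$. Neither $s$ nor the constants depend on $n$. \qed

\end{document}
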